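\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{$C^{1,1}$ isometric immersions of complete surfaces\\ with variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A complete simply connected surface with Gauss curvature $K<0$ has a locally $C^{1,1}$ isometric immersion into $\bR^3$ if $|\nabla K|/|K|\le(4-\delta)\max\{\sqrt{|K|/3},1/d\}$ outside a compact set. Here $\delta>0$ and $d$ is the distance from a fixed point. The metric needs no symmetry, and the curvature may be arbitrary on a compact set, stay away from zero, or tend to $-\infty$. The class therefore contains many metrics for which Efimov's theorem excludes a $C^2$ immersion. The proof constructs a locally bounded weak solution of the Gauss--Codazzi equations by an adaptive subdivision of the surface into thin sectors. The key estimate bounds the change of the asymptotic directions in a sector by its angular width.
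\end{abstract}

\section{Introduction}

This paper proves that a complete simply connected surface of negative curvature can be realised in Euclidean three-space with a locally Lipschitz normal, under one scale-invariant condition on the gradient of the curvature at infinity.

\subsection{The mathematical model}
Let $(M,g)$ be a smooth, complete, simply connected surface with Gauss curvature $K=-k^2<0$, where $k>0$. The isometric immersion problem asks for a map $y:M\to\bR^3$ with
\begin{equation}\label{iso}
\partial_iy\cdot\partial_jy=g_{ij}\quad\text{in }M.
\end{equation}
The class $C^{1,1}_{\rm loc}=W^{2,\infty}_{\rm loc}$ consists of the maps with locally bounded second derivatives. Its solutions of \eqref{iso} obey the Gauss equation almost everywhere and describe sheets of locally finite bending energy. Fix $o\in M$ and set $d:=\dist(\bullet,o)$. The hypothesis of this paper is
\begin{equation}\label{H}
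\limsup_{d\to\infty}\ \frac{|\nabla K|}{|K|\,\max\{\sqrt{|K|/3},\,1/d\}}<4 .
\end{equation}
It does not depend on the choice of $o$.

\subsection{A brief literature review}
Hilbert \cite{Hilbert} excluded smooth solutions of \eqref{iso} for $K=-1$, and Efimov \cite{Efimov} excluded $C^2$ solutions whenever $\sup K<0$. Solutions of class $C^1$ always exist by the theorem of Nash and Kuiper \cite{Kuiper}, and every geodesic disc has a smooth immersion by a theorem of Poznyak \cite{Poznyak}. See \cite{HH,Rozendorn} for surveys.

Yau \cite{Yau} asked for conditions under which the entire surface can be realised. The answers in the smooth class require decay of the curvature. Hong \cite{Hong} assumed that $d^{2+\delta}|K|$ eventually decreases along rays, together with bounds on derivatives of $\log|K|$. Cao, Han, Huang, and Wang \cite{CHHW} treated finite total curvature with controlled oscillations.

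Chen, Slemrod, and Wang \cite{CSW} began the study of the problem in $C^{1,1}$ by compensated compactness. Their work and its successors \cite{CHW,CS,Li1} concern special families of metrics or decaying curvature, often on a part of the surface only. The recent paper \cite{Li2} constructs semiglobal $W^{2,p}$ immersions.

A different line of work exploits points at which more than two asymptotic curves cross. Rozendorn used such points to build weakly irregular surfaces whose metric is not prescribed; see \cite{Rozendorn}. Gemmer and Venkataramani \cite{GV} and Shearman and Venkataramani \cite{SV} obtained $C^{1,1}$ immersions of bounded hyperbolic discs by gluing sectors along asymptotic curves at these \emph{branch points}. Their constructions rest on the sine-Gordon equation and hence on constant curvature.

\subsection{Contributions}
Theorem~\ref{main} states that \eqref{H} suffices for a solution $y\in C^{1,1}_{\rm loc}(M;\bR^3)$ of \eqref{iso}. To the author's knowledge, no earlier theorem immerses complete surfaces with this regularity when the curvature is variable and neither symmetric nor decaying. Condition \eqref{H} holds in each of the following cases.
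\begin{enumerate}
\item[(i)] The function $|K|^{-1/2}$ has a Lipschitz constant less than $2/\sqrt3$ outside a compact set.
\item[(ii)] $M$ is the universal cover of a closed surface with $K<0$ and $|\nabla K|<(4/\sqrt3)|K|^{3/2}$. These metrics form a $C^3$-open set on every closed surface of genus at least two.
\item[(iii)] Outside a compact set, $K=-d^{-\alpha}e^{\chi}$ with any real $\alpha<4$ and a bounded function $\chi$ with $|\nabla\chi|=o(\max\{d^{-\alpha/2},d^{-1}\})$.
\end{enumerate}
In (ii), and in (iii) with $\alpha\le0$, there is no $C^2$ solution by Efimov's theorem. In (iii) the range $\alpha\le 2$ is that of infinite total curvature, which lies outside the theorems of \cite{CHHW,Hong}.

The proof takes three ideas from the literature: gluing at branch points \cite{GV,SV}, Poznyak's solutions with nearly parallel asymptotic directions \cite{Poznyak}, and the sign preservation for Riemann invariants that is used in \cite{CHW,Hong}. The new ingredient is an estimate in a frame that is parallel along rays for a connection adapted to $K$. In a sector between two rays, the asymptotic directions change by at most a constant times the angular width. Very thin sectors can therefore be filled up to any prescribed radius. The filling is then cut into still thinner sectors, and only sign conditions pass from one step to the next.

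\subsection{Structure of the paper}
Section~2 reduces \eqref{iso} to the construction of asymptotic nets with matching boundaries. Section~3 contains the a~priori analysis of thin sectors and of a large central piece. Section~4 describes the adaptive construction and states the main results. Section~5 proves them.

\subsection{General notation}
The surface $M$ is oriented, $J$ is the rotation by $\pi/2$, and $\nabla$ is the Levi-Civita connection. The notation $V\wedge Y>0$ means that $(V,Y)$ is a positive basis. Subscripts $u,v,r,\theta,x$ on functions denote partial derivatives. An inequality for a piecewise smooth function is understood to hold for all one-sided values. For $T>0$, set $\Delta(T):=\{u,v\ge0:\ u+v\le T\}$.

\section{Asymptotic nets for the Gauss--Codazzi equations}
This section recalls the weak Gauss--Codazzi equations, builds solutions from asymptotic nets, and writes the net equation in geodesic coordinates.

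\subsection{The Gauss--Codazzi equations}
Write the shape operator as $J\beta$ for a field $\beta$ of endomorphisms of $TM$. Symmetry, the Gauss equation, and the Codazzi equation become
\begin{equation}\label{GC}
\operatorname{tr}\beta=0,\qquad\det\beta=-k^2,\qquad
\int_M\langle\nabla V\wedge\beta\rangle=0\quad\text{for all }V\in C_c^\infty(TM),
\end{equation}
where $\langle\nabla V\wedge\beta\rangle(Y_1,Y_2):=g(\nabla_{Y_1}V,\beta Y_2)-g(\nabla_{Y_2}V,\beta Y_1)$. Since $M$ is diffeomorphic to $\bR^2$, the fundamental theorem of surface theory applies in the following form.

\begin{thm}[surfaces with little regularity \cite{Mardare}]\label{mardare}
If $\beta\in L^\infty_{\rm loc}$ satisfies \eqref{GC}, then \eqref{iso} has a solution $y\in W^{2,\infty}_{\rm loc}(M;\bR^3)$ with shape operator $J\beta$.\qed
\end{thm}

\subsection{Nets and patches}
With $\psi:=\frac12\log k$, define the torsion-free connection
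\[
D_VY:=\nabla_VY+(V\psi)Y+(Y\psi)V .
\]
A \emph{net} is a continuous map $X(u,v)$ into $M$ that is smooth on the closed cells of a finite axis-parallel grid and satisfies
\begin{equation}\label{net}
D_uX_v=D_vX_u=0 .
\end{equation}
This is a form of the classical equations in asymptotic coordinates \cite{HH,Rozendorn}. In a chart it reads $X_{uv}+\Gamma(X)(X_u,X_v)=0$ with smooth $\Gamma$. Picard iteration for $(X,X_u,X_v)$ gives the following standard facts.

\begin{lem}[Goursat problem]\label{goursat}
Let $X(\bullet,0)$ and $X(0,\bullet)$ be given continuous, piecewise smooth curves with a common initial point.
(a) There is a unique net with these data on a small square. Its size depends only on a bound for the speeds of the curves and on a compact set that contains them.
(b) If the net exists on a rectangle, then it also exists there for all data nearby in $W^{1,\infty}$, and it depends continuously on the data in $W^{1,\infty}$.\qed
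\end{lem}

A \emph{patch} is a net $X$ with $X_v\wedge X_u>0$ on a finite union $\Omega$ of closed axis-parallel rectangles, together with a sign $\eps\in\{+,-\}$. Curves on which only $u$ varies get the \emph{colour} $\eps$, and curves on which only $v$ varies get the colour $-\eps$. Orient $\Omega$ by $dv\wedge du$. The image of $\partial\Omega$ splits by colour into two one-dimensional currents $\partial^+X$ and $\partial^-X$, and the pair is the \emph{coloured boundary} $\partial X$. An oriented curve $c$ of colour $\pm$ is written $c^\pm$. Sums of such curves are equal if the currents of each colour agree.

\begin{lem}[gluing]\label{glue}
Consider a family of patches whose images are locally finite in $M$ and whose coloured boundaries sum to zero. Suppose that some nonempty open set is covered exactly once. Then \eqref{iso} has a solution in $C^{1,1}_{\rm loc}$ that is smooth outside a locally finite union of smooth arcs.
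\end{lem}

\begin{proof}
All Jacobians are positive. Hence the sum of the currents $X_\#\Omega$ is $M$ weighted by the number of preimages. It has no boundary, so this number is constant almost everywhere, and it equals one by assumption.

On each patch define $\beta X_u:=\eps kX_u$ and $\beta X_v:=-\eps kX_v$. This defines $\beta\in L^\infty_{\rm loc}$ almost everywhere on $M$, with $\operatorname{tr}\beta=0$ and $\det\beta=-k^2$. The pull-back of $\beta$ is the vector-valued form $\eps k(X_u\,du-X_v\,dv)$. Its exterior covariant derivative is
\[
-\eps\big(\nabla_v(kX_u)+\nabla_u(kX_v)\big)\,du\wedge dv=-2\eps k\,D_uX_v\,du\wedge dv=0 .
\]
Apply Stokes' theorem on each cell. The interior grid lines cancel, because the tangential derivative of $X$ is the same on both sides. This shows
\[
\int_\Omega X^*\langle\nabla V\wedge\beta\rangle=(\partial^+X-\partial^-X)\big(k\,g(V,\bullet)\big).
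\]
The sum over all patches proves \eqref{GC}, and Theorem~\ref{mardare} provides $y$. Outside the images of the cell boundaries, the number of preimages is locally constant and $\beta$ is smooth. The Gauss--Weingarten equations then show that $y$ is smooth there.
\end{proof}

\subsection{Ray charts}
A \emph{ray chart} is a positively oriented system of polar or Fermi coordinates $(r,\theta)$, so that $g=dr^2+B^2d\theta^2$. The variable $\theta$ ranges over an open interval, and $r$ is unbounded above. Set
\[
W:=B\sqrt k,\qquad E_1:=k^{-1}\partial_r .
\]
The \emph{ray} $\gamma_z$ is the forward integral curve of $E_1$ with $\gamma_z(0)=z$. The definition of $D$ gives
\begin{equation}\label{Dr}
D_{\partial_r}\partial_r=\frac{k_r}{k}\,\partial_r,\qquad
D_{\partial_r}\partial_\theta=D_{\partial_\theta}\partial_r=\frac{W_r}{W}\,\partial_\theta+\psi_\theta\,\partial_r .
\end{equation}
Hence $E_1$ and the form $W\,d\theta$ are $D$-parallel along rays. Choose a vector field $E_2$ with $W\,d\theta(E_2)=1$ that is also $D$-parallel along rays. Subject to this normalisation, $E_2$ can be prescribed on any smooth graph $r=r(\theta)$. Define the smooth matrix $G$ by $D_{\partial_\theta}E_j=W\sum_iG_{ij}E_i$. Then \eqref{Dr} shows
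\begin{equation}\label{G21}
G_{21}=\frac{W_r}{kW}.
\end{equation}
For a net in this chart, write
\[
X_u=aE_1+PE_2,\qquad X_v=bE_1-QE_2 .
\]
Then $\theta_u=P/W$ and $\theta_v=-Q/W$, and $X_v\wedge X_u>0$ means $aQ+bP>0$. Equation \eqref{net} becomes
\begin{equation}\label{frame}
\begin{aligned}
a_v&=Q\,(G_{11}a+G_{12}P),\qquad & P_v&=Q\,(G_{21}a+G_{22}P),\\
b_u&=-P\,(G_{11}b-G_{12}Q), & Q_u&=P\,(G_{21}b-G_{22}Q).
\end{aligned}
\end{equation}
A \emph{good region} is a set $\cG=\{r>r_*,\ \theta\in I\}$, with a compact interval $I$, on which $W_r>0$.

\section{A priori analysis}
A \emph{sector} in a ray chart is a pair of curves $c_1,c_2$ with a common initial point $z$, the \emph{vertex}. Each of the two \emph{sides} consists of a compact piecewise smooth arc, possibly trivial, followed by a ray. They are parametrised so that
\[
c_1'=E_1+P_0E_2,\qquad c_2'=E_1-Q_0E_2 .
\]
The sector \emph{spans} the net with $X(u,0)=c_1(u)$ and $X(0,v)=c_2(v)$. It is \emph{monotone} if $P_0,Q_0\ge0$ and $P_0(0)+Q_0(0)>0$. Its \emph{width} is the difference of the values of $\theta$ on the two final rays.

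\begin{thm}[thin sectors]\label{thin}
Let $Z$ be a compact subset of a good region, and let $N\ge1$ and $\rho>\max_Zr$. There is $w_0>0$ with the following property. Consider a monotone sector with vertex $z\in Z$, with $P_0,Q_0\le N$, and with width $w\le w_0$. Let $T'$ be the time at which $\gamma_z$ reaches $r=\rho+1$. Then the sector spans a net on $\Delta(T')$, and this net satisfies
\begin{enumerate}
\item[(a)] $a,b\ge1/2$ and $\dist(X(u,v),\gamma_z(u+v))\le1/2$;
\item[(b)] $P,Q\ge0$ and $\inf(P+Q)>0$;
\item[(c)] $\inf_{v\ge t}P>0$ and $\inf_{u\ge t}Q>0$ for every $t>0$.
\end{enumerate}
\end{thm}

\begin{proof}
The rays from $Z$ up to $r=\rho+1$ form a compact set $Z_0$ on which $W_r>0$. Choose $0<\tau\le1/2$ so that the closed $2\tau$-neighbourhood $Z_1$ of $Z_0$ is compact in the chart and $W_r>0$ on $Z_1$. Below, $C$ depends only on $Z_0$, $Z_1$, $N$, and the frame, and $w\le1$.

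The \emph{first step} is an a~priori estimate. Suppose that the net exists on a rectangle $[0,u_*]\times[0,v_*]\subset\Delta(T')$, takes values in $Z_1$, and has $a,b>0$. Set $\lambda(u,v):=\int_0^v(G_{22}Q)(u,t)\,dt$. Then \eqref{frame} gives
\begin{equation}\label{volterra}
P(u,v)=e^{\lambda(u,v)}P_0(u)+\int_0^ve^{\lambda(u,v)-\lambda(u,t)}\,(G_{21}aQ)(u,t)\,dt .
\end{equation}
An analogous formula expresses $Q$ through $Q_0$ and the integral of $G_{21}bP$ with respect to $u$. Regard the exponentials and the factors $G_{21}a$, $G_{21}b$ as known. By \eqref{G21}, the two formulas form a linear Volterra system with positive kernels and nonnegative data. Its Neumann series shows $P,Q\ge0$.

Consequently $\theta$ is nondecreasing in $u$ and nonincreasing in $v$, so that
\[
\theta(c_2(v))\le\theta(X(u,v))\le\theta(c_1(u)).
\]
The range of $\theta$ thus has length at most $w$. Since $P=W\theta_u$ and $Q=-W\theta_v$, all coordinate lines satisfy
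\begin{equation}\label{L1}
\int P\,du\le Cw,\qquad\int Q\,dv\le Cw .
\end{equation}
The first line of \eqref{frame} is a linear differential equation for $(a,P)$ with the coefficient matrix $QG$. The second is one for $(b,-Q)$ with the coefficient matrix $-PG$. Gronwall's lemma and \eqref{L1} prove
\begin{equation}\label{close}
|(a,P)(u,v)-(1,P_0(u))|+|(b,Q)(u,v)-(1,Q_0(v))|\le Cw .
\end{equation}
Follow the parameter path from $(0,0)$ through $(u,0)$ to $(u,v)$. By \eqref{L1}--\eqref{close}, its image has the velocity $E_1$ up to an error of $L^1$ norm at most $Cw$. A second application of Gronwall's lemma gives
\begin{equation}\label{close2}
\dist(X(u,v),\gamma_z(u+v))\le Cw .
\end{equation}

The \emph{second step} is existence. Choose $w_0$ with $Cw_0\le\tau$. The estimates for $v_*=0$ or $u_*=0$ and a continuity argument show that both sides obey \eqref{close2} up to the time $T'$. Divide any rectangle $[0,u_*]\times[0,v_*]\subset\Delta(T')$ into small cells and solve on them row by row. By the first step, the data of each new cell have $a,b\ge1/2$, have bounded speed, and lie within distance $\tau$ of $Z_0$. If the cells are small, Lemma~\ref{goursat}.a yields a solution on the new cell with $a,b>0$ and with values in $Z_1$. The first step then applies to it. By uniqueness, the solutions on all these rectangles define one net on $\Delta(T')$, and it satisfies (a).

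The \emph{third step} is strict positivity. By symmetry, assume $P_0(0)>0$. The kernels of the Volterra system are bounded below. Formula \eqref{volterra} gives $t_0,c>0$ with $P\ge c$ for $u\le t_0$. The formula for $Q$ then gives $Q\ge c'\min\{u,t_0\}$ with $c'>0$. Inserting this into \eqref{volterra} shows $P\ge c''v$ for $u\ge t_0$, with $c''>0$. These bounds imply (b) and (c).
\end{proof}

The central part of $M$ needs a different solution, because $W_r$ may change sign there. Let $(r,x)\in\bR^2$ be the positively oriented Fermi coordinates along a geodesic $\{r=0\}$ through $o=(0,0)$. The next lemma is Poznyak's construction \cite{Poznyak}, in the form needed below.

\begin{lem}[central net]\label{core}
Let $L,R>0$. There is a smooth net $X$ that maps an open set diffeomorphically onto a neighbourhood of $\{|r|\le R,\ |x|\le L\}$ and satisfies
\[
a,b,P,Q>0,\qquad r_u,r_v>0,\qquad x_u>0>x_v .
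\]
The directions of $X_u$ and $X_v$ can be made uniformly as close to $\partial_r$ as desired.
\end{lem}

\begin{proof}
Seek vector fields $Y_+=E_1+pE_2$ and $Y_-=E_1-qE_2$ such that $D_{Y_-}Y_+$ is a multiple of $Y_+$ and $D_{Y_+}Y_-$ is a multiple of $Y_-$. This means
\begin{align*}
Y_-p&=q\,\big(G_{21}+(G_{22}-G_{11})p-G_{12}p^2\big),\\
Y_+q&=p\,\big(G_{21}-(G_{22}-G_{11})q-G_{12}q^2\big).
\end{align*}
Substitute $(p,q)=\delta(\tilde p,\tilde q)$ and prescribe $\tilde p=\tilde q=1$ on $r=0$. The result is a diagonal quasilinear hyperbolic system with the evolution variable $r$, and it depends smoothly on $\delta$. At $\delta=0$ it is a family of ordinary differential equations. By \eqref{G21}, their solution is $\tilde p=\tilde q=W(r,x)/W(0,x)>0$. Cut off the coefficients for $|x|\ge L+3$. Continuous dependence for hyperbolic systems gives, for small $\delta>0$, a smooth positive solution on $\{|r|\le R+1,\ |x|\le L+2\}$ that is bounded uniformly in $\delta$.

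Consider a point with $|r|<R+1$ and $|x|<L+1$. The integral curves of $Y_-$ and $Y_+$ through it meet $\{r=0\}$ at values of $x$ that are called $u$ and $-v$, respectively. Along these curves $r$ increases, while $x$ decreases on the first and increases on the second. They are transversal and meet only once, so $(u,v)$ are smooth coordinates. The inverse map $X$ has $X_u=aY_+$ and $X_v=bY_-$ with $a,b>0$. The vector $D_vX_u=D_uX_v$ is a multiple of both $Y_+$ and $Y_-$ and therefore vanishes. The remaining assertions follow as $\delta\to0$.
\end{proof}

\section{Adaptive refinement and the main results}

\subsection{Fronts and staircases}
Fix a good region $\cG=\{r>r_*,\ \theta\in I\}$. Let $X$ be a net with a sign $\eps$. Let $\Lambda$ be a curve in its domain, from $e$ to $e'$, along which $u$ strictly increases and $v$ strictly decreases.

Choose successive \emph{nodes} $e=z_0,z_1,\dots,z_n=e'$ on $\Lambda$, with $z_i=(u_i,v_i)$. The \emph{staircase} $\Sigma$ is the axis-parallel path that leads from each $z_{i-1}$ through the \emph{inner corner} $(u_{i-1},v_i)$ to $z_i$. The $n$ regions between $\Sigma$ and $\Lambda$ are the \emph{teeth}. The staircase is \emph{fine} if all teeth have small diameter.

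The pair $F=(X,\Lambda)$ is a \emph{front} if the domain of $X$ contains all small teeth, if $\theta(X(e)),\theta(X(e'))\in I$, and if
\begin{equation}\label{front}
r>r_*,\qquad a,b>0,\qquad P,Q\ge0,\qquad P+Q>0
\end{equation}
hold near $\Lambda$ in the domain of $X$. Then $X$ maps small teeth into $\cG$, and $\theta$ strictly increases from node to node. Write $\gamma_i$ for the ray from $X(z_i)$. The region beyond the staircase is to be filled with patches of total coloured boundary
\begin{equation}\label{chain}
C(F,\Sigma):=\gamma_0^{-\eps}-\gamma_n^{\eps}-X(\Sigma).
\end{equation}
Here the segments of $\Sigma$ carry the colours given by $X$.

Let $\eta>0$ and $0<i<n$, and let $(r_i,\theta_i)$ be the coordinates of $X(z_i)$. The \emph{bent ray} $\tilde\gamma_i$ is the curve
\[
\theta=\theta_i+\eta\min\{r-r_i,1\},\qquad r\ge r_i .
\]
Set $\tilde\gamma_0:=\gamma_0$. The triple $(F,\Sigma,\eta)$ defines two kinds of sectors.
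\begin{itemize}
\item The $i$-th \emph{valley}, for $1\le i\le n$, has the sign $\eps$. Its vertex is the image of the $i$-th inner corner. The side $c_1$ follows the image of $\Sigma$ to $X(z_i)$ and then $\gamma_i$. The side $c_2$ follows the image of $\Sigma$ backwards to $X(z_{i-1})$ and then $\tilde\gamma_{i-1}$.
\item The $i$-th \emph{gap}, for $0<i<n$, has the sign $-\eps$ and the sides $c_1=\tilde\gamma_i$ and $c_2=\gamma_i$.
\end{itemize}
A sector $S$ of sign $\eps_S$ has the coloured boundary $\partial S:=c_2^{-\eps_S}-c_1^{\eps_S}$. The $i$-th gap thus contributes $\gamma_i^{\eps}-\tilde\gamma_i^{-\eps}$, which cancels the two rays contributed by its neighbouring valleys. Hence
\begin{equation}\label{sum}
C(F,\Sigma)=\sum_S\partial S .
\end{equation}

\begin{lem}[refinement]\label{refine}
Let $F$ be a front and let $\rho$ be sufficiently large. Let $\Sigma$ be sufficiently fine, and then let $\eta$ be sufficiently small. For a valley or gap $S$ with vertex $z$, let $T$ be the time at which $\gamma_z$ reaches $r=\rho$. Then $S$ spans a net on $\Delta(T)$ with the following properties.
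\begin{enumerate}
\item[(a)] $X_v\wedge X_u>0$ and $\dist(X(u,v),\gamma_z(u+v))\le1$.
\item[(b)] Both sides of $S$ are rays from the parameter $T$ onwards.
\item[(c)] The net and the segment from $(0,T)$ to $(T,0)$ form a front $F_S$ in $\cG$.
\end{enumerate}
\end{lem}

\subsection{The adaptive algorithm}
\noindent\textbf{Adaptive algorithm (FILL).}
\begin{quote}
\textbf{Input:} A front $F$ in a good region $\cG$. Set $\cF_0:=\{F\}$.\\[1mm]
\textbf{for} $\ell=0,1,2,\dots$\\
\hspace*{5mm}\textsc{Select} $\rho\ge\ell$, $\Sigma$, and $\eta$ for each front in $\cF_\ell$, as in Lemma~\ref{refine}.\\
\hspace*{5mm}\textsc{Refine} each of these fronts into valleys and gaps $S$.\\
\hspace*{5mm}\textsc{Solve} the Goursat problem in each $S$.\\
\hspace*{5mm}\textsc{Collect} the finitely many new fronts $F_S$ in $\cF_{\ell+1}$.\\[1mm]
\textbf{Output:} For each $\ell\ge1$ and each front in $\cF_\ell$, the patch obtained by removing the teeth of the selected staircase from $\Delta(T)$.
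\end{quote}

\begin{thm}[filling]\label{fill}
The algorithm runs with every sufficiently fine staircase $\Sigma$ of the input $F$. The images of its patches are locally finite in $M$ and lie within distance $1$ of $\cG$. Their coloured boundaries sum to $C(F,\Sigma)$.
\end{thm}

\subsection{Ray conditions and isometric immersions}
The construction uses three conditions on the rays at infinity, with constants $L,R\ge3$. The \emph{corners} are the four points with Fermi coordinates $(r,x)=(\pm R,\pm L)$.
\begin{description}
\item[(R1)] In polar coordinates about $o$, one has $W_r>0$ for $r>L-1$.
\item[(R2)] In Fermi coordinates, one has $rW_r>0$ for $|r|>R-1$ and $|x|\le L$.
\item[(R3)] In polar coordinates about each corner, one has $W_r>0$ on every ray whose initial direction makes an angle of at most $\pi/2$ with $\nabla d$.
\end{description}

\begin{thm}[immersion from the ray conditions]\label{abstractthm}
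Suppose {\bf(R1)}--{\bf(R3)}. Then \eqref{iso} has a solution $y\in C^{1,1}_{\rm loc}(M;\bR^3)$ that is smooth outside a locally finite union of smooth arcs.
\end{thm}

\begin{thm}[main result]\label{main}
Let $(M,g)$ be a smooth, complete, simply connected surface with $K<0$ and \eqref{H}. Then {\bf(R1)}--{\bf(R3)} hold for suitable $L$ and $R$. In particular, $M$ has an isometric immersion into $\bR^3$ of class $C^{1,1}_{\rm loc}$ that is smooth outside a locally finite union of smooth arcs.
\end{thm}

\begin{rem}[regularity]
If $\sup K<0$, then $C^{1,1}_{\rm loc}$ cannot be replaced by $C^2$, by Efimov's theorem. The image of each interior node is a branch point, at which six asymptotic arcs meet.
\end{rem}

\begin{rem}[scope]
The theorem provides an immersion, which need not be injective. It gives no bound for the principal curvatures that is uniform on $M$. It is not claimed that the constant $4$ in \eqref{H} is optimal.
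\end{rem}

\section{Proofs}
The first two subsections analyse the algorithm. The third assembles the immersion, and the last derives the ray conditions from \eqref{H}.

\subsection{Proof of Lemma~\ref{refine}}
The images of $\Lambda$ and of all sufficiently small teeth lie in a compact set $Z\subset\cG$. On these teeth, $P/a$ and $Q/b$ are bounded by some $N\ge1$. Let $\rho>\max_Zr+2$, and take $w_0$ from Theorem~\ref{thin}. Choose $\Sigma$ so fine that $\theta_i-\theta_{i-1}\le w_0$ for all $i$. For small $\eta$, every bent ray lies in $\cG$, because $\theta_i<\theta_n$ for $i<n$.

\emph{The gaps.} The first piece of $\tilde\gamma_i$ has the tangent
\[
\partial_r+\eta\partial_\theta=(k+O(\eta))E_1+\eta WE_2 .
\]
Thus, for small $\eta$, a gap is a monotone sector of width $\eta$ with $Q_0=0$ and $0\le P_0\le1$. Theorem~\ref{thin} applies to it.

\emph{The valleys.} For $\eta=0$, a valley is monotone by \eqref{front} and has width at most $w_0$. Theorem~\ref{thin} gives a net on $\Delta(T')$ with $T'>T$, and this net has $\inf(aQ+bP)>0$. As $\eta\to0$, the sides of the valley converge in $W^{1,\infty}$ to those for $\eta=0$. Finitely many rectangles in $\Delta(T')$ cover $\Delta(T)$. By Lemma~\ref{goursat}.b, the valley spans a net on $\Delta(T)$ for small $\eta$, and this net converges in $W^{1,\infty}$ to the net for $\eta=0$.

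This proves (a) for both kinds of sectors, together with $a,b>0$. Near the parameter $T$, both sides satisfy $r>\max_Zr+1$. Their non-radial parts lie in $\{r\le\max_Zr+1\}$, so (b) follows.

For a gap, (c) follows from Theorem~\ref{thin}.b. For a valley it remains to check the signs of $P$ and $Q$ near the segment $u+v=T$. Fix a small neighbourhood of the end point $(T,0)$. By Theorem~\ref{thin}.c and convergence, $Q>0$ holds there for small $\eta$. Moreover $G_{21}>0$ holds there, and $P(u,0)=0$ because the side is a ray. Formula \eqref{volterra} shows $P\ge0$ in this neighbourhood. The same argument gives $P>0$ and $Q\ge0$ near $(0,T)$. Near the remaining compact part of the segment, $P$ and $Q$ have a positive lower bound for $\eta=0$, and so they are positive for small $\eta$. This proves \eqref{front} and hence (c).\qed

\subsection{Proof of Theorem~\ref{fill}}
Lemma~\ref{refine} shows that every step can be carried out. Consider a sector $S$, its front $F_S$, and the staircase $\Sigma_S$ selected for $F_S$ in the next step. Let $X_S$ denote the resulting patch. Its boundary runs along $c_2$ up to the parameter $T$, follows the staircase, and returns along $c_1$. Lemma~\ref{refine}.b and \eqref{chain} therefore give
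\begin{equation}\label{step}
\partial S=\partial X_S+C(F_S,\Sigma_S).
\end{equation}
Induction with \eqref{sum} and \eqref{step} shows, for every $\ell\ge1$, that
\begin{equation}\label{telescope}
C(F,\Sigma)=\sum_{j=1}^{\ell}\ \sum_{F_S\in\cF_j}\partial X_S+\sum_{F_S\in\cF_\ell}C(F_S,\Sigma_S).
\end{equation}

By Lemma~\ref{refine}.a, each front in $\cF_\ell$ lies in $\{r\ge\ell-2\}$. Its staircase may be taken so fine that it lies in $\{r\ge\ell-3\}$. The last sum in \eqref{telescope} is then supported in this set, and the patches of level $\ell+1$ lie in $\{r\ge\ell-4\}$. These sets leave every compact subset of $M$ as $\ell\to\infty$. This proves local finiteness and the boundary identity. All vertices lie in $\cG$, so Lemma~\ref{refine}.a also gives the bound on the distance from $\cG$.\qed

\subsection{Proof of Theorem~\ref{abstractthm}}
Let $X$ be the net of Lemma~\ref{core} for the rectangle $\Pi:=\{|r|\le R,\ |x|\le L\}$, with the sign $+$. The proof fills the exterior of $\Pi$ from its four sides and its four corners. The substitution $(r,x,u,v)\mapsto(-r,-x,-u,-v)$ preserves all orientations and colours. It therefore suffices to describe two sides and two corners.

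\emph{Step one: two geometric facts.} The curve $\{x=L\}$ is a complete geodesic that does not contain $o$. A geodesic from $o$ meets it at most once, and then transversally. Hence
\begin{equation}\label{transversal}
dx(\nabla d)>0\quad\text{on }\{x=L\}.
\end{equation}
The distance $|r|$ from the geodesic $\{r=0\}$ is convex along geodesics and vanishes at $o$. Hence $\pm dr(\nabla d)>0$ at the corners $(\pm R,L)$.

\emph{Step two: the sides are fronts.} Traverse $\partial\Pi$ in the positive sense. Along the side $r=R$, the coordinate $x$ increases, so $u$ increases and $v$ decreases. By Lemma~\ref{core} and {\bf(R2)}, the preimage of this side is a front of sign $+$ in the good region $\{r>R-1,\ |x|\le L\}$.

Along the side $x=L$, the coordinate $r$ decreases, so both $u$ and $v$ decrease. Use the parameters $(u',v'):=(-v,u)$. They preserve the orientation and change the sign of the net to $-$. Use polar coordinates about $o$, with the angle $\theta$. By \eqref{transversal}, the line $\{x=L\}$ is a graph over $\theta$, and $\theta$ increases in the direction opposite to the Fermi field $\partial_r$. Choose the polar field $E_2$ tangent to this line. On the line, the $E_1$-component of a vector is then a positive multiple of its $x$-component. Since
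\[
X_{u'}=-X_v\quad\text{and}\quad X_{v'}=X_u
\]
have positive $x$-components, $a,b>0$ holds in the polar frame. Choose the central net so that the directions of $X_u$ and $X_v$ are close enough to the Fermi field $\partial_r$. Then $\theta_{u'}>0>\theta_{v'}$, which means $P,Q>0$. By {\bf(R1)}, this side is a front of sign $-$ in a good region contained in $\{d>L-1\}$.

Thus the sides give four fronts $F_1,\dots,F_4$ with alternating signs $\eps_j$. Apply Theorem~\ref{fill} to each of them with a fine staircase $\Sigma_j$. By the monotonicity of $r$ and $x$ in Lemma~\ref{core}, all teeth lie in $X^{-1}(\Pi)$. The teeth of two adjacent sides are separated by a coordinate line through their common corner. Removing the teeth from $X^{-1}(\Pi)$ therefore leaves an injective \emph{central patch}. It covers a neighbourhood of $o$ and has the coloured boundary $\sum_jX(\Sigma_j)$.

By \eqref{chain}, the central patch and the four fillings together have a coloured boundary that consists of eight rays. Let $\alpha_j$ be the last ray of $F_j$ and $\omega_j$ the first ray of $F_{j+1}$, with indices modulo four. Both start at the same corner. Since $-\eps_{j+1}=\eps_j$, the remaining boundary is
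\begin{equation}\label{rest}
\sum_{j=1}^4\big(\omega_j^{\eps_j}-\alpha_j^{\eps_j}\big).
\end{equation}
One of $\alpha_j$ and $\omega_j$ has the initial direction $\nabla d$, and the other is a Fermi ray. By step one, the positive rotation from $\alpha_j$ to $\omega_j$ has an angle in $(0,\pi/2)$.

\emph{Step three: the corners.} Consider two geodesic rays $c_2$ and $c_1$ from a corner $z$ that lie between $\alpha_j$ and $\omega_j$, with $c_2'(0)\wedge c_1'(0)>0$. Their parametrisations by $E_1$ are smooth up to $z$. By Lemma~\ref{goursat}, they span a smooth net $\hat X$ on $\Delta(T)$ for small $T$, and $\hat X_v\wedge\hat X_u>0$.

In normal coordinates at $z$,
\[
\hat X(u,v)=u\,c_1'(0)+v\,c_2'(0)+O(u^2+v^2).
\]
The function $\det(\hat X,\hat X_u)$ vanishes for $v=0$, and its derivative in $v$ at the origin is $\det(c_2'(0),c_1'(0))>0$. For small $T$, it is therefore positive when $v>0$. Similarly, $\det(\hat X,\hat X_v)$ vanishes for $u=0$ and is negative when $u>0$. In polar coordinates about $z$, this means $P,Q\ge0$ and $P+Q>0$ away from the origin. The angle between the two rays is acute, so $r_u,r_v>0$ holds there as well.

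The image of the segment $u+v=T$ is thus a smooth graph over $\theta$. Choose $E_2=\partial_\theta/W$ on it. Then $a=kr_u>0$ and $b=kr_v>0$ on the segment. By {\bf(R3)}, the segment is a front in the good region between the two rays. Apply Theorem~\ref{fill} to it, and add the patch of $\hat X$ with the teeth removed. As in \eqref{step}, this yields a locally finite family of patches with the coloured boundary $c_2^{-\eps}-c_1^{\eps}$, for either choice of the sign $\eps$.

Let $\mu_j$ be the ray that bisects the angle between $\alpha_j$ and $\omega_j$. Use this construction once with $(c_2,c_1,\eps)=(\alpha_j,\mu_j,-\eps_j)$ and once with $(c_2,c_1,\eps)=(\mu_j,\omega_j,\eps_j)$. The two coloured boundaries add up to
\[
\big(\alpha_j^{\eps_j}-\mu_j^{-\eps_j}\big)+\big(\mu_j^{-\eps_j}-\omega_j^{\eps_j}\big)=\alpha_j^{\eps_j}-\omega_j^{\eps_j}.
\]
The sum over $j$ cancels \eqref{rest}.

\emph{Step four: conclusion.} The family of all patches is locally finite and has zero coloured boundary. The good regions of the four sides lie in $\{d>2\}$. The same holds at the corners, because $d$ is convex and does not decrease initially along the rays used there. The small patches $\hat X$ lie close to the corners. By Theorem~\ref{fill}, only the central patch meets a small neighbourhood of $o$, and it covers this neighbourhood once. Lemma~\ref{glue} concludes the proof.\qed

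\subsection{Proof of Theorem~\ref{main}}
Set $m_0:=\max\{k/\sqrt3,\,1/d\}$. By \eqref{H}, there are $0<\vartheta<1$ and $R_0\ge1$ with
\begin{equation}\label{Hk}
|\nabla\log k|\le2\vartheta m_0\quad\text{on }\{d\ge R_0\}.
\end{equation}
Fix $\vartheta<\lambda<1$. In polar coordinates, and in Fermi coordinates with $r>0$, the function $m:=B_r/B$ is positive and satisfies $m_r+m^2=k^2$. Set $\kappa:=m/k$.

Consider a ray and a number $r_1$ such that
\begin{equation}\label{pre}
d\ge R_0\quad\text{and}\quad m\ge\lambda/d\qquad\text{for }r\ge r_1 .
\end{equation}
At a point with $r\ge r_1$ and $\kappa<\lambda/\sqrt3$, one has $\lambda/d\le\kappa k<\lambda k/\sqrt3$. Hence $m_0=k/\sqrt3>1/d$ there, and \eqref{Hk} gives
\begin{equation}\label{riccati}
\kappa_r=k(1-\kappa^2)-\kappa\,(\log k)_r
\ge k\Big(1-\kappa^2-\frac{2\vartheta\kappa}{\sqrt3}\Big)
\ge\frac23(1-\vartheta)k\ge\frac{1-\vartheta}{d}.
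\end{equation}
So the inequality $\kappa\ge\lambda/\sqrt3$ persists once it holds. It holds at the latest when $(1-\vartheta)\int_{r_1}^rd^{-1}\,dr$ reaches $1$. From then on $m\ge\lambda m_0$, and
\begin{equation}\label{Wpos}
\frac{W_r}{W}=m+\frac12(\log k)_r\ge(\lambda-\vartheta)\,m_0>0 .
\end{equation}
It remains to verify \eqref{pre} in the three situations.

On a ray from $o$, the comparison with the Euclidean plane gives $m\ge1/r=1/d$. Thus \eqref{pre} holds with $r_1=R_0$, and \eqref{Wpos} holds beyond a radius that is the same for all rays. This proves {\bf(R1)} for some $L\ge\max\{3,R_0\}$.

On a Fermi ray with $|x|\le L$, one has $r\le d\le r+L$ and $(1/m)_r\le1$. The values $m(1,x)$ have a positive lower bound, so $m\ge1/(r+C)$ for $r\ge1$, uniformly in $|x|\le L$. Thus \eqref{pre} holds with a common $r_1$, and \eqref{Wpos} holds beyond a common radius. The same argument applies for $r<0$ and proves {\bf(R2)} for some $R\ge3$.

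Finally, consider a ray from a corner $z$ whose initial direction makes an angle of at most $\pi/2$ with $\nabla d$. The law of cosines in nonpositive curvature gives $d^2\ge d(z)^2+r^2$. Hence $d\ge L\ge R_0$ and $m\ge1/r\ge1/d$, so \eqref{pre} holds for every $r_1>0$. Since $\kappa\to\infty$ as $r\to0$, the inequality $\kappa\ge\lambda/\sqrt3$ holds on the entire ray. Now \eqref{Wpos} proves {\bf(R3)}, and Theorem~\ref{abstractthm} provides the immersion.\qed

\end{document}
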